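\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,enumerate}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Orb}{\mathcal{O}}
\newcommand{\spinc}{$\mathrm{spin}^c$}
\newcommand{\hfred}{HF_{\rm red}}
\newcommand{\ared}[1]{\mathbf{A}_{{\rm red},#1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Seifert fibred surgeries of large slope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exceptional surgery slopes of a hyperbolic knot of genus $g$ in $S^3$ are conjectured to have absolute value at most $4g$. We show that an integer slope $p$ yielding a Seifert fibred space satisfies $|p|\leq 4g+7$. The coefficient $4$ is optimal, and the best general bound known before was roughly $21g$. The main step is to show that if $p\geq 4g+8$, then only a negative torus knot can have a Seifert fibred $p$-surgery which is not an $L$-space. The proof uses the absolute grading on Heegaard Floer homology to identify the surgered manifold and the class of the meridian, followed by an area estimate in the base orbifold.
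\end{abstract}
\maketitle

\section{Introduction}
A slope $p/q$ is {\em exceptional} for a hyperbolic knot $K\subseteq S^3$ if the surgery $S^3_{p/q}(K)$ is not hyperbolic. It is a long-standing problem to bound these slopes in terms of the genus $g(K)$. Goda and Teragaito conjectured that lens space slopes have absolute value at most $4g(K)-1$ \cite{GT}, and Teragaito conjectured the bound $4g(K)$ for toroidal slopes \cite{Ter}. The expected general statement is the following (cf.\ \cite{Ni}).

\begin{conj}\label{conj:4g}
If $p/q$ is an exceptional slope for a hyperbolic knot $K\subseteq S^3$, then $|p/q|\leq 4g(K)$.
\end{conj}

Rasmussen proved that lens space slopes are bounded by $4g(K)+3$ \cite{Ras}; see \cite{Guo} for recent work on that case. Ni proved the conjecture for fibred knots with right-veering or left-veering monodromy, a class which includes the $L$-space knots \cite{Ni}. For Seifert fibred surgeries on arbitrary knots, the best bound known to us comes from the 6-theorem \cite{Agol,Lac}. Ni and Zhang deduced from it that $|p|\leq\frac{43}{4}(2g(K)-1)$ \cite{NZ}, and the cusp volume estimate of \cite{GHMTY} lowers the constant to $6\sqrt3\approx 10.4$. This is about five times the conjectured bound. In this paper we prove the conjecture for integer Seifert fibred surgeries, up to an additive constant.

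\begin{thm}\label{thm:main}
Let $K\subseteq S^3$ be a hyperbolic knot and let $p$ be an integer. If $S^3_p(K)$ is a Seifert fibred space, then
\[|p|\leq 4g(K)+7.\]
\end{thm}

No restriction is placed on the number of exceptional fibres. For $n\geq 3$ the $(-2,3,2n+1)$-pretzel knot is hyperbolic of genus $n+2$, and its $(4n+7)$-surgery is Seifert fibred \cite{BH}. So the theorem determines the growth rate of these slopes.

\begin{cor}
For $g\geq 5$, the largest integer Seifert fibred slope on a hyperbolic knot of genus $g$ lies between $4g-1$ and $4g+7$.
\end{cor}

\begin{rem}
Theorem~\ref{thm:main} falls short of the Seifert fibred case of Conjecture~\ref{conj:4g} in two ways. It leaves open the integers with $4g<|p|\leq 4g+7$. It also says nothing about non-integer slopes, which conjecturally never yield Seifert fibred spaces on a hyperbolic knot (see \cite[Conjecture~1.3]{McC}).
\end{rem}

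In view of Ni's theorem, what has to be understood is surgeries which are not $L$-spaces. For these we obtain a classification, valid for all knots.

\begin{thm}\label{thm:nonLspace}
Let $K\subseteq S^3$ be a knot and let $p\geq 4g(K)+8$ be an integer. If $S^3_p(K)$ is Seifert fibred and is not an $L$-space, then $K$ is a negative torus knot.
\end{thm}

The strategy comes from McCoy's work on characterizing slopes \cite{McC}. Two surgery descriptions of one manifold give two labelings of its \spinc-structures, which differ by an affine map. McCoy showed that when the slope is somewhat larger than $4g$, the $d$-invariants force the labelings to agree up to conjugation. The genus and fibredness of the knot can then be read off one \spinc-structure at a time. We carry out this comparison in a situation where the second description is a plumbing, and no second knot is given in advance.

\begin{thm}\label{thm:recovery}
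Under the hypotheses of Theorem~\ref{thm:nonLspace}, there is a negative torus knot $T$ and an orientation-preserving homeomorphism $S^3_p(K)\cong S^3_p(T)$ under which the meridians of $K$ and $T$ are homologous up to sign. Moreover, $K$ is fibred and $g(K)=g(T)$.
\end{thm}

At the corresponding point \cite{McC} appeals to the 6-theorem, which would lose the coefficient $4$. We instead use the agreement of the labelings a second time. It gives two congruences modulo $p$ for a Seifert surface of $K$ projected to the base orbifold, and these force the surface to cover more area than it has unless the meridian is homotopic into a fibre.

\begin{thm}\label{thm:torus}
If $p\geq 4g(K)+8$ and $K$ satisfies the conclusions of Theorem~\ref{thm:recovery}, then $K$ is a torus knot.
\end{thm}

Several other ideas are borrowed. The threshold $4g$ enters through an inequality of Rasmussen, as it does in \cite{Ras}. The lattice embedding in Section~\ref{sec:negative}, and its relation to the $d$-invariants, is due to Greene \cite{Gre}. Straightening surfaces to bound their area goes back to Thurston, and was applied to knots of small rational genus by Calegari and Gordon \cite{CG}.

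\section{Heegaard Floer homology}
All Heegaard Floer groups have $\Z/2\Z$ coefficients. A rational homology sphere $Y$ is an {\em $L$-space} if $\hfred(Y,\mathfrak{s})=0$ for every \spinc-structure $\mathfrak s$. Reversing the orientation changes the sign of $d(Y,\mathfrak s)$ and preserves the rank of $\hfred(Y,\mathfrak s)$.

\subsection{Integer surgeries}
Let $K$ have genus $g$ and let $p>0$. Let $W$ be the trace of $p$-surgery on $K$ and let $\sigma$ generate $H_2(W)$. A \spinc-structure on $S^3_p(K)$ is labeled by $i\in\Z/p\Z$ if it extends over $W$ with $\langle c_1,\sigma\rangle\equiv 2i-p \bmod 2p$. Adding one to the label corresponds to acting by the class of a meridian of $K$. We always represent $i$ by an integer with $|i|\leq p/2$.

The knot Floer complex determines integers $V_0\geq V_1\geq\dots\geq 0$ and finite-dimensional vector spaces $\ared{k}$ for $k\in\Z$; see \cite[Section~2]{McC}. Let $\nu^+$ be the least $k$ with $V_k=0$. Ni and Wu \cite{NW} proved that
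\begin{equation}\label{eq:d}
4d(S^3_p(K),i)=\frac{(p-2|i|)^2}{p}-1-8V_{|i|},
\end{equation}
and Rasmussen \cite[Theorem~2.3]{Ras} proved that
\begin{equation}\label{eq:V}
V_k\leq\Big\lceil\frac{g-k}{2}\Big\rceil \quad\text{for } 0\leq k\leq g.
\end{equation}
The remaining facts we need are contained in \cite[Propositions~2.3, 2.4 and~2.8]{McC}.

\begin{prop}\label{prop:knotfacts}
Let $K$ be a non-trivial knot of genus $g$.
\begin{enumerate}[(i)]
\item If $p\geq 2\nu^+-1$, then $\hfred(S^3_p(K),i)\cong\bigoplus_{s\in\Z}\ared{i+ps}$.
\item We have $\ared{k}=0$ for $|k|\geq g$, and $g-1$ is the largest $k$ with $V_k+\rk\ared{k}>0$. The knot is fibred if and only if $V_{g-1}+\rk\ared{g-1}=1$.
\item If $K$ is a negative torus knot, then $V_k=0$ for all $k\geq0$, we have $\ared{k}\neq0$ for $|k|<g$, and $\rk\ared{g-1}=1$.
\end{enumerate}
\end{prop}

In particular, if $p\geq 2g$, then
\begin{equation}\label{eq:good}
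V_{|i|}=0\quad\text{and}\quad \hfred(S^3_p(K),i)=0\qquad\text{for } g\leq|i|\leq p/2.
\end{equation}

\subsection{Plumbings}
A basis $\B$ of a positive-definite integral lattice is {\em obtuse} if $u\cdot v\leq 0$ for all distinct $u,v\in\B$. We call its elements {\em vertices} and call $v^2=v\cdot v$ the {\em weight} of $v$. Distinct vertices are {\em adjacent} if $u\cdot v\neq0$. A lattice vector is {\em effective} if it is a non-negative combination of vertices. Let $\chi$ be the quadratic function determined by
\[\chi(v)=1\ \text{ for } v\in\B,\qquad \chi(x+y)=\chi(x)+\chi(y)+x\cdot y.\]
We say that $\B$ is {\em rational} if $\chi(x)\geq1$ for every non-zero effective $x$.

Let $Y$ be a rational homology sphere which is Seifert fibred over $S^2$ with at least three exceptional fibres. One of $\pm Y$ bounds a positive-definite plumbing $X$ along a star-shaped tree with at least three legs, in which every weight on a leg is at least $2$. We orient the spheres so that adjacent vertices have pairing $-1$. They then form an obtuse basis $\B$ of $\Lambda=H_2(X)$. The \spinc-structures on $\partial X$ correspond to the characteristic covectors of $\Lambda$ modulo $2\Lambda$.

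\begin{thm}[Ozsv\'ath--Szab\'o \cite{OS}, N\'emethi \cite{Nem}]\label{thm:plumbing}
Let $n$ be the rank of $\Lambda$ and let $\mathfrak s$ be a \spinc-structure on $\partial X$.
\begin{enumerate}[(i)]
\item The least norm $\kappa^2$ of a characteristic covector $\kappa$ representing $\mathfrak s$ is $n+4d(\partial X,\mathfrak s)$.
\item If $\hfred(\partial X,\mathfrak s)=0$, then any two representatives of least norm are joined by a sequence of such representatives in which consecutive terms differ by $\pm2v$ with $v\in\B$.
\item If $\B$ is rational, then $\partial X$ is an $L$-space.
\end{enumerate}
\end{thm}

Part (ii) follows from \cite[Theorem~1.2]{OS}. In the description of $HF^+(\partial X,\mathfrak s)$ given there, the lowest grading consists of the functions on the representatives of least norm which are invariant under these moves. That grading has rank one when $\hfred$ vanishes.

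We also use the following generalization of a theorem of Elkies.

\begin{thm}[Owens--Strle \cite{OwS}]\label{thm:OwS}
Let $\Lambda$ be a positive-definite integral lattice of rank $n$ and determinant $p$. Suppose that every characteristic covector has norm at least $n-1+1/p$ if $p$ is odd, or at least $n-1$ if $p$ is even. Then $\Lambda\cong\Z^{n-1}\oplus\langle p\rangle$.
\end{thm}

\subsection{Connected subsets of a cube}
Let $\B$ be an obtuse basis of a sublattice $\Lambda\subseteq\Z^N$. We refer to the standard basis vectors of $\Z^N$ as {\em coordinates}, and identify a set of coordinates with its sum in $\{0,1\}^N$. A set $Q\subseteq\{0,1\}^N$ is {\em connected} if any two of its elements are joined within $Q$ by steps $S\mapsto S\pm v$ with $v\in\B$.

\begin{lem}\label{lem:top}
Let $Q\neq\emptyset$ be the intersection of $\{0,1\}^N$ with a coset of $\Lambda$. If $Q$ is connected, then it has a {\em top element} $S$, meaning that $S-S'$ is effective for all $S'\in Q$.
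\end{lem}
\begin{proof}
Suppose that $S$, $S+u$ and $S+v$ lie in $Q$ for distinct vertices $u,v$. Then $u$ and $v$ have the same sign on any coordinate where both are non-zero. As $u\cdot v\leq0$, their supports are disjoint, so $S+u+v\in Q$. The process of adding vertices within $Q$ is thus locally confluent, and it terminates. By the diamond lemma, the element at which it ends is the same for all starting points in a connected set.
\end{proof}

We say that $\B$ is {\em triangular} if, after reordering the coordinates $e_1,\dots,e_N$ and changing some of their signs, every vertex has the form $e_k-\sum_{l\in L}e_l$ with $L\subseteq\{1,\dots,k-1\}$, and distinct vertices have distinct $k$.

\begin{lem}\label{lem:triangular}
A triangular basis is rational. If $\Lambda=\Z^N$ and $\{0,1\}^N$ is connected, then $\B$ is triangular.
\end{lem}
\begin{proof}
For a triangular basis we have $\chi(x)=\frac12\sum_k x_k(x_k+1)$, where $x_k=x\cdot e_k$, since the right-hand side has the two defining properties of $\chi$. The last non-zero entry of a non-zero effective vector is positive, so $\chi\geq 1$ on such vectors.

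Now suppose that $\Lambda=\Z^N$ and that the cube is connected. The vertices which occur as steps span $\Z^N$. So all vertices occur, and their entries lie in $\{0,\pm1\}$. Change signs so that the top element is $(1,\dots,1)$. Then every coordinate is effective. Some vertex $v$ can be subtracted from the top element, so $v$ is a sum of coordinates. A vertex is not a sum of two non-zero effective vectors, so $v$ is a single coordinate, say $e_1$. The other vertices have $e_1$-entry $0$ or $-1$. Deleting this entry gives an obtuse basis of $\Z^{N-1}$ for which the cube is connected, and we conclude by induction.
\end{proof}

We say that $\B$ is {\em starlike} if it consists of a non-empty set of pairwise adjacent vertices, the {\em core}, together with some {\em tails}. A tail is a sequence $t_1,\dots,t_l$ of vertices of weight at least $2$ such that $t_i\cdot t_{i+1}=-1$ for all $i$, and $t_0\cdot t_1=-1$ for one core vertex $t_0$. There are no other adjacencies involving the vertices of a tail. The basis of a star-shaped plumbing is starlike, with the central vertex as its core. For $x\in\Lambda$, let $\xi(x)$ be the sum of the coefficients of the core vertices in $x$.

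\begin{lem}\label{lem:short}
Let $\B$ be starlike with no vertex of weight $1$, and let $x\neq0$ be effective with $\xi(x)\leq1$. Then $x^2\geq2$. If $x^2=2$, then $x$ is either a vertex or a sum of two effective vectors of norm $2$.
\end{lem}
\begin{proof}
For a tail $t_1,\dots,t_l$ attached to $t_0$, let $x_i$ be the coefficient of $t_i$ in $x$, and put $x_{l+1}=0$. The norm $x^2$ is the weight of the core vertex occurring in $x$, if there is one, plus a term
\[\sum_{i=1}^l(t_i^2-2)x_i^2+\sum_{i=0}^l(x_i-x_{i+1})^2-x_0^2\]
for each tail. If $x_0=1$, this term is non-negative, and vanishes only if $x$ restricts to the sum of an initial segment of vertices of weight $2$. If $x_0=0$ and $x$ is non-zero on the tail, the term is at least $2$, with equality only if $x$ restricts to the sum of a segment of vertices of weight $2$. Hence $x^2\geq2$, with equality only if $x$ is the sum over a subtree of vertices of weight $2$. If this subtree has more than one vertex, we split off a leaf.
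\end{proof}

\section{Proving Theorem~\ref{thm:recovery}}
Throughout this section, $K$ is a non-trivial knot of genus $g$, we have $p\geq 4g+8$, and $Y=S^3_p(K)$. We assume that $Y$ is Seifert fibred over $S^2$ with at least three exceptional fibres, and we let $X$, $\Lambda$, $\B$ and $n$ be as in Theorem~\ref{thm:plumbing}. The two orientations of $\partial X$ are treated separately.

\subsection{The case $\partial X=Y$}
\begin{prop}\label{prop:positive}
If $\partial X=Y$, then $V_k(K)=0$ for all $k\geq0$, and $Y\cong S^3_p(T)$ for a negative torus knot $T$.
\end{prop}
\begin{proof}
By Theorem~\ref{thm:plumbing}(i) and \eqref{eq:d}, the least norm in the class $i$ is
\[n-1+\frac{(p-2|i|)^2}{p}-8V_{|i|}.\]
For $|i|<g$, it follows from \eqref{eq:V} that this is at least
\[n-1+(p-4|i|)-4(g-|i|+1)\geq n+3.\]
For $|i|\geq g$ we have $V_{|i|}=0$. Theorem~\ref{thm:OwS} therefore applies, and $\Lambda\cong\Z^{n-1}\oplus\langle p\rangle$. The least norms in the $p$ classes of this lattice are the numbers $n-1+(p-2|i|)^2/p$. Comparing the two sums over all classes shows that every $V_{|i|}$ vanishes.

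Now consider the class $i=g$. Its representatives of least norm have arbitrary entries $\pm1$ on $\Z^{n-1}$, and take one fixed value $\pm(p-2g)$ on the generator of $\langle p\rangle$. By \eqref{eq:good} and Theorem~\ref{thm:plumbing}(ii), they are joined by moves $\pm2v$, and such a $v$ must lie in $\Z^{n-1}$. So the vertices lying in $\Z^{n-1}$ form a basis $\B'=\B\setminus\{v_*\}$ of $\Z^{n-1}$ for which the cube is connected. By Lemma~\ref{lem:triangular}, $\B'$ is triangular and rational.

A path with all weights at least $2$ has determinant greater than $1$, so it cannot be a component of $\B'$. Thus $\B'$ is connected, it contains the central vertex $v_0$, and $v_*$ is a leaf. A triangular basis of $\Z^{n-1}$ contains a vertex of weight $1$, so $v_0^2=1$. If $v_0$ had three neighbours $v_1,v_2,v_3$ in $\B'$, we would have $\chi(2v_0+v_1+v_2+v_3)=0$. It follows that the tree has exactly three legs, and that one of them consists of $v_*$ alone.

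The chain $\B'$ has determinant $1$. It therefore describes $S^3$, with a Seifert fibration whose exceptional fibres have orders $a,b\geq2$, the determinants of the other two legs. The unknot corresponding to $v_*$ is a regular fibre, and so is a torus knot $T=T_{a,\pm b}$. Blowing down $\B'$ exhibits $Y$ as surgery on $T$ with framing $v_*^2-ab=\det\Lambda=p$. The third exceptional fibre of $Y$ has order $v_*^2=p+ab$, so $T$ is negative \cite{Mos}.
\end{proof}

\subsection{The case $\partial X=-Y$}\label{sec:negative}
In this case we show that $Y$ is an $L$-space. The substance is the following statement about lattices. For $\sigma\in\Z^N$ with non-negative entries, let $|\sigma|_1$ be the sum of the entries and put
\[Q_j=\{S\in\{0,1\}^N \,|\, S\cdot\sigma=j\}.\]
We call a coordinate $e$ {\em null} if $e\cdot\sigma=0$ and {\em light} if $e\cdot\sigma=1$.

\begin{prop}\label{prop:slices}
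Let $\gamma\geq1$ be an integer, let $M$ be the maximum of $\gamma$ and the entries of $\sigma$, and suppose that the number $m$ of light coordinates satisfies
\[m\geq 2\gamma+2M+2.\]
Let $\B$ be a starlike basis of $\sigma^\perp$. If $Q_j$ is connected for all $\gamma\leq j\leq|\sigma|_1-\gamma$, then $\B$ is rational.
\end{prop}
\begin{proof}
The plan is to find a long tail made of differences of light coordinates. Deleting those coordinates will turn the overlapping sets $Q_j$ into a whole connected cube.

\begin{claim}\label{cl:mass}
Every vertex has entries in $\{0,\pm1\}$, and is non-zero with any given sign on at most $M$ light coordinates.
\end{claim}
\begin{proof}[Proof of Claim]
The lattice $\sigma^\perp$ is generated by the null coordinates, the differences of light coordinates, and the vectors obtained by subtracting $f\cdot\sigma$ light coordinates from a coordinate $f$ with $f\cdot\sigma\geq2$. Each of these is a difference of two elements of $Q_M$. As $Q_M$ is connected, the vertices occurring as steps in $Q_M$ span $\sigma^\perp$. Hence every vertex is a difference of two elements of $Q_M$.
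\end{proof}

Suppose that some vertex has weight $1$. It lies in the core, and after a change of sign it is a null coordinate $z$. By Claim~\ref{cl:mass}, every other vertex has $z$-entry $0$ or $-1$. Deleting $z$ gives an obtuse basis $\B'$ for which the sets $Q_j$ are still connected. This basis is starlike, with core consisting of the neighbours of $z$. If $x'$ denotes $x$ with its $z$-entry $x_z$ deleted, then
\[\chi(x)=\chi'(x')+\tfrac12x_z(x_z+1),\]
so $\B$ is rational if $\B'$ is. By induction on $N$, we may therefore assume that no vertex has weight $1$.

Extend $\xi$ linearly to $\R^N$. Let $\eta$ be a small generic perturbation of $\xi$ which is positive on every vertex. Label the light coordinates so that $\eta(e_1)>\dots>\eta(e_m)$. Then $\xi(e_1)\geq\dots\geq\xi(e_m)$.

\begin{claim}\label{cl:effective}
The vector $e_a-e_{a+1}$ is effective for $\gamma\leq a\leq m-\gamma$.
\end{claim}
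\begin{proof}[Proof of Claim]
For $\gamma\leq j\leq|\sigma|_1-\gamma$, let $S_j$ be the top element of $Q_j$ given by Lemma~\ref{lem:top}. It is the unique maximum of $\eta$ on $Q_j$, so its light coordinates are $e_1,\dots,e_{n_j}$ for some $n_j$. We have $n_\gamma\leq\gamma$ and $n_{|\sigma|_1-\gamma}\geq m-\gamma$. If $e$ is a light coordinate in $S_{j+1}\setminus S_j$, then $S_j+e\in Q_{j+1}$ and $S_{j+1}-e\in Q_j$. Comparing values of $\eta$ gives $S_{j+1}=S_j+e$. Thus $n_{j+1}\leq n_j+1$ for all $j$, and each $a$ in the stated range equals some $n_j$. For this $j$ we have $S_j-(e_a-e_{a+1})\in Q_j$, which proves the claim.
\end{proof}

\begin{claim}\label{cl:variation}
We have $\xi(e_\gamma)-\xi(e_{m-\gamma+1})\leq2$.
\end{claim}
\begin{proof}[Proof of Claim]
If $\xi$ is constant on $Q_\gamma$, then it is constant on the light coordinates. So assume that it is not. Taking complements, it is not constant on $Q_{|\sigma|_1-\gamma}$ either. By connectedness, there are a maximum $S$ of $\xi$ on $Q_\gamma$ and a core vertex $v$ with $S-v\in Q_\gamma$. Choose $S'$ and $v'$ in the same way for $Q_{|\sigma|_1-\gamma}$. The vertices $v$ and $v'$ are equal or adjacent, so some coordinate $f$ lies in both supports. Put $t=f\cdot\sigma$.

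Suppose that $t=0$. Then $f$ can be added to or removed from $S_\gamma$, so one of $\pm f$ is effective, and Lemma~\ref{lem:short} gives $|\xi(f)|\geq2$. Exactly one of $S$ and $S-v$ contains $f$. Adding or removing $f$ therefore raises $\xi$ by at least $2$ on one of these two sets. This is impossible, since both are within $1$ of the maximum. So $t\geq1$.

Let $R$ be whichever of $S$ and $S-v$ contains $f$. The set $R-f$ contains at most $\gamma-t$ light coordinates, so we can add $t$ of $e_1,\dots,e_\gamma$ to it and obtain an element of $Q_\gamma$. As $R$ is within $1$ of the maximum, this gives
\[t\,\xi(e_\gamma)\leq\xi(f)+1.\]
Similarly, let $R'$ be whichever of $S'$ and $S'-v'$ omits $f$. We can remove $t$ of $e_{m-\gamma+1},\dots,e_m$ from $R'+f$, which gives
\[\xi(f)\leq t\,\xi(e_{m-\gamma+1})+1.\]
The claim follows by combining the two inequalities.
\end{proof}

Consider the $m-2\gamma+1$ vectors $e_a-e_{a+1}$ of Claim~\ref{cl:effective}. Those on which $\xi\leq1$ are vertices. Indeed, otherwise Lemma~\ref{lem:short} would write one of them as a sum of effective vectors $e_a-f$ and $f-e_{a+1}$, and $f$ would be a light coordinate with $\eta(e_a)>\eta(f)>\eta(e_{a+1})$. Those with $\xi=1$ are core vertices, so any two of them are adjacent and hence consecutive. By Claim~\ref{cl:variation}, $\xi$ vanishes on all of the vectors except for at most one, or two consecutive ones. This leaves a run of at least $(m-2\gamma-1)/2$ consecutive vectors which are vertices of a tail.

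We thus have a set $A$ of $r$ light coordinates, with
\[r\geq M+2,\]
which can be ordered so that the successive differences form a segment $P$ of a tail. Choose such an $A$ with $r$ as large as possible.

Let $u$ be a vertex outside $P$. If $u$ is not adjacent to $P$, its entries are constant on $A$. Otherwise $u$ is adjacent to one end of $P$, and its entries are constant on $A$ apart from the coordinate at that end. Since $r-1>M$, Claim~\ref{cl:mass} shows that the constant is zero. So the only vertices outside $P$ whose supports meet $A$ are the neighbours of $P$, of which there are at most two. Each meets $A$ in one end coordinate, and they use different ends.

Deleting the coordinates in $A$ maps $\sigma^\perp$ onto $\Z^{N-r}$, with kernel spanned by $P$. The image $\B'$ of $\B\setminus P$ is therefore a basis of $\Z^{N-r}$. The pairings between distinct vertices are unchanged, so $\B'$ is obtuse. The image of $Q_j$ is
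\[\{S\in\{0,1\}^{N-r}\,|\,j-r\leq S\cdot\sigma\leq j\},\]
and it is connected for $\gamma\leq j\leq|\sigma|_1-\gamma$. These images cover the cube because $r\geq\gamma$. Consecutive images intersect because the entries of $\sigma$ are smaller than $r$. Hence $\{0,1\}^{N-r}$ is connected, and $\B'$ is triangular by Lemma~\ref{lem:triangular}.

Suppose that the tail continues beyond $P$, away from the core. This part of the tail is a component of $\B'$, and so has determinant $1$ there. Only its first vertex has had its weight lowered, so that vertex has weight $1$ in $\B'$. In $\B$ it is then the difference of an end coordinate of $A$ and a light coordinate outside $A$. This contradicts the maximality of $r$.

So $P$ has exactly one neighbour $u$. After changing the signs of all the coordinates in $A$ if necessary, we may label them $f_1,\dots,f_r$ so that $P=\{f_2-f_1,\dots,f_r-f_{r-1}\}$ and $u\cdot f_r=-1$. Placing $f_1,\dots,f_r$ before the other coordinates shows that $\B$ is triangular, and hence rational.
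\end{proof}

\begin{prop}\label{prop:negative}
If $\partial X=-Y$, then $Y$ is an $L$-space.
\end{prop}
\begin{proof}
We set up the lattice embedding as in \cite{Gre}. The closed manifold $W\cup_Y X$ is positive definite, so its intersection lattice is $\Z^N$ with $N=n+1$ \cite{Don}. The generator $\sigma$ of $H_2(W)$ becomes a primitive vector with $\sigma^2=p$, and $\Lambda=\sigma^\perp$. We choose signs so that the entries of $\sigma$ are non-negative.

Let $s\equiv p\bmod2$ with $|s|\leq p$. The characteristic vectors $\kappa\in\Z^N$ with $\kappa\cdot\sigma=s$ correspond, by restriction to $\Lambda$, to the representatives of a \spinc-structure $i$ with $|i|=(p-|s|)/2$. By Theorem~\ref{thm:plumbing}(i) and \eqref{eq:d}, their least norm is
\[\frac{s^2}{p}+n-4d(Y,i)=N+8V_{|i|}.\]
So some $\kappa\in\{\pm1\}^N$ satisfies $\kappa\cdot\sigma=s$ if and only if $|s|\leq p-2\nu^+$. As $|\sigma|_1\leq p$, this shows that $|\sigma|_1=p-2\nu^+$.

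Put $\gamma=g-\nu^++1\geq1$ and write $\kappa=2S-(1,\dots,1)$. For $\gamma\leq j\leq|\sigma|_1-\gamma$, the set $Q_j$ corresponds to the representatives of least norm in a class with $|i|\geq g$. By \eqref{eq:good} and Theorem~\ref{thm:plumbing}(ii), it is connected.

Writing $\sigma_k$ for the entries of $\sigma$, we have $\sum_k\sigma_k(2-\sigma_k)=2|\sigma|_1-p=p-4\nu^+$. Therefore
\[m=p-4\nu^++\sum_{\sigma_k\geq2}\sigma_k(\sigma_k-2)\geq4\gamma+4+\sum_{\sigma_k\geq2}\sigma_k(\sigma_k-2).\]
If $M=\gamma$, this gives $m\geq2\gamma+2M+2$ at once. Otherwise $M\geq2$ is an entry of $\sigma$, and the same inequality follows from $M(M-2)\geq2M-4$ and $\gamma\geq1$. By Proposition~\ref{prop:slices}, $\B$ is rational. So $Y$ is an $L$-space by Theorem~\ref{thm:plumbing}(iii).
\end{proof}

\subsection{Comparing the labelings}
\begin{proof}[Proof of Theorem~\ref{thm:recovery}]
Lens spaces, and rational homology spheres which are Seifert fibred over $\mathbb{RP}^2$, are $L$-spaces \cite{BGW}. So $K$ is non-trivial, and $Y=S^3_p(K)$ is Seifert fibred over $S^2$ with at least three exceptional fibres. By Propositions~\ref{prop:negative} and~\ref{prop:positive}, all the $V_k(K)$ vanish and $Y\cong S^3_p(T)$ for a negative torus knot $T$.

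The two labelings of the \spinc-structures on $Y$ differ by an affine bijection $\phi$ of $\Z/p\Z$. The $V_k(T)$ also vanish, so \eqref{eq:d} gives $|\phi(i)|=|i|$ for all $i$. Thus $\phi(0)=0$ and $\phi(1)=\pm1$, and the two meridians are homologous up to sign.

Since $\hfred(Y,g)=0$, Proposition~\ref{prop:knotfacts}(i) and~(iii) show that $g(T)\leq g$. The sums in Proposition~\ref{prop:knotfacts}(i) then have at most one non-zero term for either knot, and so $\rk\ared{k}(K)=\rk\ared{k}(T)$ for all $k\geq0$. By Proposition~\ref{prop:knotfacts}(ii), $K$ is fibred and has genus $g(T)$.
\end{proof}

\section{Surgeries on negative torus knots}
In this section we prove Theorem~\ref{thm:torus}. Let $T=T_{a,-b}$ with $2\leq a<b$, and let $K$ be a fibred knot with fibre $F$ of genus $g=(a-1)(b-1)/2$. We assume that $p\geq4g+8$, that $Y=S^3_p(K)\cong S^3_p(T)$, and that the knots are oriented so that their meridians $\mu_K$ and $\mu_T$ are homologous in $Y$. Note that
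\[ab=4g+2-(a-2)(b-2)<p.\]

The manifold $Y$ is Seifert fibred over the hyperbolic orbifold $\Orb=S^2(a,b,c)$, where $c=p+ab$, and the fibre $k_0$ of order $c$ is the core of the surgery on $T$ \cite{Mos}. We have
\begin{equation}\label{eq:area}
ab\Area(\Orb)=2\pi\Big(2g-1-\frac{ab}{c}\Big),\qquad\text{where}\quad \frac{ab}{c}<\frac12.
\end{equation}
Let $\rho\colon\pi_1(Y)\to PSL_2(\R)$ be the holonomy of $\Orb$. The universal cover of $Y$ is an $\R$-bundle over $\Hy$, so equivariant homotopies in $\Hy$ lift to $Y$. The {\em area} of a $2$-chain in $Y$ will mean the integral of the pull-back of the area form of $\Orb$.

The boundary of $F$ is homotopic in $Y$ to $\mu_K^{-p}$. Since $\Orb$ is compact, $\rho(\mu_K)$ is either hyperbolic or has a fixed point in $\Hy$. We consider these possibilities in turn.

\subsection{Hyperbolic meridians}
Suppose that $\rho(\mu_K)$ is hyperbolic. Homotope $F$ in $Y$ so that its boundary runs $p$ times around a loop $k\simeq\mu_K^{-1}$ which projects to a closed geodesic. The hypothesis on the meridians is used in the following lemma.

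\begin{lem}\label{lem:congruences}
For a suitable orientation of $\Orb$, and the corresponding orientation of $k_0$, the following hold.
\begin{enumerate}[(i)]
\item If $k'$ is a loop homologous to $k$ and disjoint from $k_0$, then any $2$-chain with boundary $pk'$ has intersection number with $k_0$ congruent to $1$ modulo $p$.
\item $\Area(F)/2\pi$ is an integer congruent to $2g-2$ modulo $p$.
\end{enumerate}
\end{lem}
\begin{proof}
Place $\mu_T$ on the boundary of a thin fibred neighbourhood of $k_0$. The fibre surface of $T$ and a meridian disc of this neighbourhood give a chain $C$ with $\partial C=-p\mu_T$ and $C\cdot k_0=\pm1$. Orient $\Orb$ so that $C$ has degree $ab$ outside the neighbourhood. The curve $\mu_T$ projects to a circle winding once around the cone point. So the degree of $C$ near the cone point, which is $c\,(C\cdot k_0)$, equals $ab\pm p$. This forces $C\cdot k_0=1$. A chain with boundary $pk'$ differs from $C$ by a cycle and $p$ times a homology between $k'$ and $-\mu_T$. As $H_2(Y)=0$, this proves (i).

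Now shrink the neighbourhood onto $k_0$, so that $\Area(C)=ab\Area(\Orb)$. If $A$ is a homology between $k$ and the limit of $-\mu_T$, then
\[\Area(F)=\Area(C)+p\Area(A).\]
The area form is, up to sign, the curvature of the pull-back to $Y$ of the tangent bundle of $\Orb$. The holonomy of this bundle is trivial along $k$, and is a rotation by $\pm2\pi/c$ along $k_0$. Hence $\Area(F)\in2\pi\Z$ and $\Area(A)\in\pm2\pi/c+2\pi\Z$. By \eqref{eq:area},
\[\frac{\Area(F)}{2\pi}\in 2g-1+\frac{-ab\pm p}{c}+p\Z.\]
As $0<p-ab<c$, integrality forces the negative sign, which proves (ii).
\end{proof}

Let $\mathcal X\subseteq\Hy$ be the preimage of the cone point of order $c$. In the triangle with angles $\pi/a$, $\pi/b$ and $\pi/c$, let $R$ be the length of the altitude from the last vertex. The open discs $B(x,R)$ with $x\in\mathcal X$ are disjoint. Put
\[\theta=\cos(\pi/a)+\cos(\pi/b).\]
If the altitude divides the angle $\pi/c$ into $\alpha_1$ and $\alpha_2$, then $\theta=(\sin\alpha_1+\sin\alpha_2)\cosh R\leq(\pi/c)\cosh R$. So the area $\beta$ of each disc satisfies
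\begin{equation}\label{eq:disc}
\beta=2\pi(\cosh R-1)\geq2c\theta-2\pi.
\end{equation}

Let $\tau$ be a non-degenerate geodesic triangle with vertices outside these discs. For $x\in\mathcal X$ and $0<s<R$, define
\[i_{\tau,x}(s)=\begin{cases}2-j&\text{if $B(x,s)$ meets $\tau$ and meets exactly $j$ of its sides,}\\0&\text{if $B(x,s)$ is disjoint from $\tau$.}\end{cases}\]
Let $\omega$ be the measure on $[0,R]$ for which $\omega([d,R])$ is the area of the cap cut from $B(x,R)$ by a geodesic at distance $d$ from $x$. Its total mass is $\beta/2$.

\begin{lem}\label{lem:triangle}
We have $\int i_{\tau,x}\,d\omega=\Area(\tau\cap B(x,R))$. There is at most one $x\in\mathcal X$ for which $B(x,R)$ meets all three sides of $\tau$.
\end{lem}
\begin{proof}
The sides of $\tau$ meet $B(x,R)$ in disjoint chords. If $x\in\tau$, then $\tau\cap B(x,R)$ is the disc with the caps of these chords removed. If $x\notin\tau$ and the intersection is non-empty, then it is the cap of the nearest chord with the other caps removed. In both cases the formula follows from the definition of $\omega$.

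Two disjoint discs are separated by a geodesic. Two vertices of $\tau$ lie in the same closed half-plane of this geodesic, and the side joining them misses one of the discs.
\end{proof}

\begin{prop}\label{prop:hyperbolic}
The element $\rho(\mu_K)$ is not hyperbolic.
\end{prop}
\begin{proof}
Suppose that it is. Triangulate $F$ with a single vertex, lying on $\partial F$. There are $4g-1$ triangles. Send the vertex to a point of $k$ whose projection lies outside the discs, and straighten the projection of each triangle. Choose a lift $\tau\subseteq\Hy$ of each one. Let $\varepsilon_\tau$ be $1$, $-1$ or $0$ according to whether $\tau$ is positively oriented, negatively oriented or degenerate. Let $t_\pm$ be the numbers of positive and negative triangles, and let $A_\pm$ be their total unsigned areas.

Each triangle has area less than $\pi$, so $|\Area(F)|<(4g-1)\pi$. As $p>4g$, Lemma~\ref{lem:congruences}(ii) gives
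\[A_+-A_-=(4g-4)\pi.\]
Since $A_+\leq(4g-1-t_-)\pi$, it follows that $A_-\leq(3-t_-)\pi$. We also have $A_-\leq t_-\pi$, and $A_->0$ if $t_->0$. Therefore
\begin{equation}\label{eq:fewnegative}
t_-\leq2,\qquad A_-\leq\pi\qquad\text{and}\qquad A_+\leq(4g-3)\pi.
\end{equation}

Summing over the non-degenerate triangles, define
\[I(s)=\sum_\tau\varepsilon_\tau\sum_{x\in\mathcal X}i_{\tau,x}(s).\]
We show that $I(s)\equiv2\bmod p$ whenever no edge is tangent to a circle $\partial B(x,s)$. For an oriented edge $E$, form paths $E^r$ and $E^l$ by replacing every chord in a disc $B(x,s)$ by the boundary arc on its right or on its left, respectively. The chain $E^r+E^l$ changes sign when $E$ is reversed.

Suppose that a positive triangle meets $B(x,s)$ and has $j$ sides meeting it. Pushing all its sides to the right gives a cycle with winding number $1$ about $x$. Pushing them all to the left gives winding number $1-j$. In general, then, the sum of $E^r+E^l$ over the sides of $\tau$ has winding number $\varepsilon_\tau i_{\tau,x}(s)$ about $x$, and for a degenerate triangle it has winding number zero.

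When we sum over all the triangles, the modifications along interior edges cancel. So $I(s)$ is the sum of the intersection numbers with $k_0$ of two chains with boundaries $pk^r$ and $pk^l$, where $k^r$ and $k^l$ are the corresponding modifications of $k$. By Lemma~\ref{lem:congruences}(i), we can write
\[I(s)=2-p\,\psi(s)\quad\text{with }\psi(s)\in\Z.\]

Next we bound $I$ from below. We have $i_{\tau,x}\geq0$ unless $B(x,R)$ meets all three sides of $\tau$, and we always have $-1\leq i_{\tau,x}\leq2$. By Lemma~\ref{lem:triangle}, a positive triangle thus contributes at least $-1$ to $I(s)$. Let $J(s)\geq0$ be the sum of $i_{\tau,x}(s)$ over all negative triangles $\tau$ and all $x$ for which $B(x,R)$ does not meet all three sides of $\tau$. By Lemma~\ref{lem:triangle} and \eqref{eq:fewnegative}, we have $\int J\,d\omega\leq A_-\leq\pi$ and
\[I(s)\geq-t_+-2t_--J(s)\geq-(4g+1)-J(s).\]
Where $\psi\geq1$, this gives
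\[J\geq p\psi-4g-3\geq(p-4g-3)\psi\geq5\psi.\]
The inequality $J\geq5\psi$ is trivial where $\psi\leq0$. Hence $\int\psi\,d\omega\leq\pi/5$.

By Lemma~\ref{lem:triangle}, $\int I\,d\omega$ is the signed area of the parts of the triangles lying in the discs, which is at most $A_+$. Therefore
\[\beta-\frac{\pi p}{5}\leq\int I\,d\omega\leq(4g-3)\pi.\]
Combining this with \eqref{eq:disc}, we obtain
\begin{equation}\label{eq:final}
2\theta(p+ab)\leq(4g-1)\pi+\frac{\pi p}{5}.
\end{equation}

Since $2\theta\geq1>\pi/5$, it suffices to show that \eqref{eq:final} fails for $p=4g+8$. The right-hand side is then $\pi(24g+3)/5<16g+2$. The left-hand side is at least $16g+2$, as the following cases show.
\begin{itemize}
\item If $a=2$, it equals $(16g+20)\cos\frac{\pi}{2g+1}$. This is $18$ for $g=1$. For $g\geq2$ it is at least $(16g+20)\big(1-5/(2g+1)^2\big)>16g+9$.
\item If $a=3$, then $2\theta>2.4$ and $ab=3g+3$, so it exceeds $2.4(7g+11)$.
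\item If $a\geq4$, then $2\theta>2.8$ and $ab>2g$, so it exceeds $2.8(6g+8)$.
\end{itemize}
This contradiction completes the proof.
\end{proof}

\subsection{Elliptic meridians}
\begin{prop}\label{prop:elliptic}
If $\rho(\mu_K)$ fixes a point of $\Hy$, then $K$ is a torus knot.
\end{prop}
\begin{proof}
In this case $\mu_K$ is freely homotopic in $Y$ to the $l$-th power of an exceptional fibre, of order $o\in\{a,b,c\}$ say. We have $l\neq0$ because $\mu_K$ generates $H_1(Y)$. Let $\widehat F$ be the closed surface obtained by collapsing $\partial F$ to a marked point. Then $\widehat F$ maps to $\Orb$, with the marked point going to the cone point of order $o$.

The Euler number of $Y$ is $\pm p/abc$, so the linking number of this exceptional fibre with a regular fibre is $\pm abc/op$. The degree $D$ of $\widehat F\to\Orb$ therefore satisfies $|D|=|l|abc/o$. As $c>2b$, either $|D|=ab$ or $|D|\geq2ab$.

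Take any triangulation of $\widehat F$ whose only vertex is the marked point, and straighten its $4g-2$ triangles. Their signed areas sum to $D\Area(\Orb)$, so $|D|\Area(\Orb)<(4g-2)\pi$. By \eqref{eq:area} we have $ab\Area(\Orb)>(4g-3)\pi$, which rules out $|D|\geq2ab$. Orient $\Orb$ so that $D=ab$. By \eqref{eq:area} again,
\[\sum_\tau\big(\pi-\varepsilon_\tau\Area(\tau)\big)=\frac{2\pi ab}{c}<\pi.\]
Every term is positive, and a degenerate or negative triangle would contribute at least $\pi$. So all the triangles are positive, and they fit together to give a hyperbolic cone metric on $\widehat F$ with a single cone point.

This applies to every triangulation. When an edge is flipped, all four triangles involved are positive. The quadrilateral is therefore convex and the metric is unchanged. Any two triangulations are related by flips \cite{Hat}, so we obtain a single cone metric in which every triangulation is geodesic.

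Let $x\in\Hy$ be the chosen lift of the cone point, which is fixed by the peripheral subgroup of $K$. The edge determined by $\delta\in\pi_1(F)$ has length $d(x,\rho(\delta)x)$. The monodromy of $K$ acts on $\pi_1(F)$ as conjugation by $\mu_K$, so it preserves these lengths. A compact cone surface has only finitely many geodesic arcs of bounded length from the cone point to itself. Hence some power of the monodromy fixes every edge of a triangulation, and the monodromy is freely isotopic to a periodic map. The exterior of $K$ is then Seifert fibred, so $K$ is a torus knot.
\end{proof}

Propositions~\ref{prop:hyperbolic} and~\ref{prop:elliptic} together prove Theorem~\ref{thm:torus}. The remaining results follow.

\begin{proof}[Proof of Theorem~\ref{thm:nonLspace}]
By Theorems~\ref{thm:recovery} and~\ref{thm:torus}, $K$ is a torus knot. It is negative, because $p$-surgery on a positive torus knot of genus $g$ is an $L$-space when $p\geq2g-1$.
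\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $|p|\geq4g(K)+8$. Replacing $K$ by its mirror if necessary, we may assume that $p>0$. As $K$ is hyperbolic, Theorem~\ref{thm:nonLspace} shows that $S^3_p(K)$ is an $L$-space. Then $K$ is fibred \cite{Ni07} and supports the tight contact structure on $S^3$ \cite{Hed}, so its monodromy is right-veering \cite{HKM}. Ni has shown that every exceptional slope of a hyperbolic fibred knot with right-veering monodromy lies in $[0,4g(K)]$ \cite{Ni}. This is a contradiction.
\end{proof}

\end{document}
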